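\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\begin{document}
\title[A local limit theorem for dense random subgroups]{A Local Limit Theorem for Dense Random Subgroups of $PSL_2(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The result}

Winkelmann \cite{W} showed that sufficiently many random elements near the identity of a connected Lie group generate a dense subgroup. We determine how such a subgroup is distributed in $G=PSL_2(\R)$.

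\begin{theorem}
Let $q\ge2$ and let $\mathcal C$ be a compact set of tuples $(X_1,\dots,X_q)$, each generating the Lie algebra of $G$. Then there is an $\eps_0>0$ with the following property.

For a tuple in $\mathcal C$ and $0<\eps\le\eps_0$ let
\[
\mu=\frac1{2q}\sum_{i=1}^q\bigl(\delta_{\exp(\eps X_i)}+\delta_{\exp(-\eps X_i)}\bigr),
\]
and let $\rho$ be the norm of convolution by $\mu$ on $L^2(G)$. Then there is a continuous, strictly positive function $\Psi$ on $G$ such that
\[
\lim_{n\to\infty}\rho^{-n}n^{3/2}\int f\,d\mu^{*n}=\int_G f(g)\Psi(g)\,dg
\]
for every continuous compactly supported $f$.
\end{theorem}

No arithmetic or Diophantine condition is imposed on the generators. The tuples which do not generate the Lie algebra form a null set, so we obtain:

\begin{corollary}
Let $\mathfrak b$ be a ball around $0$ in the Lie algebra. The simple random walk on the group generated by $q\ge2$ Haar random elements of $\exp(\eps\mathfrak b)$ satisfies this local limit theorem, with probability tending to one as $\eps\to0$.
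\end{corollary}

The earlier results for finitely supported measures rest on a spectral gap, which is not known for random generators (see section~\ref{earlier}). We do without it. Pairs of nearly equal words cancel oscillations at certain scales, about whose position we know very little. But the relevant walk has no drift across the scales, and it moves so slowly that it meets many of these pairs.

\section{Preparations}

\subsection{Notation}
Elements of $G$ are matrices up to sign, and $\|\cdot\|$ is the operator norm. Elements near the identity are identified with their lifts near $I$. Points of $\PP=\R/\pi\Z$ are unit vectors up to sign, and $dx$ is the invariant probability measure. We write $g\cdot x$ for the direction of the vector $gx$, and $\sigma(g,x)=2\log|gx|$.

Let $k_x$ be the rotation by $x$, let $a_d=\operatorname{diag}(e^{d/2},e^{-d/2})$, and let $n^+_t$, $n^-_t$ be the upper and lower unipotent matrices with entry $t$. The Iwasawa decomposition of $gk_x$ gives
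\begin{equation}\label{iwa}
g\,k_xa_d=k_{g\cdot x}\,a_{d+\sigma(g,x)}\,n^+_y,\qquad |y|\le\|g\|^2e^{-d}.
\end{equation}
The principal series $\pi_r$, $r\in\R$, acts unitarily on $L^2(\PP)$ by
\[
\pi_r(g^{-1})f(x)=|gx|^{-1-2ir}f(g\cdot x).
\]
The operators $T_r=\pi_r(\mu)$ are self-adjoint. We put
\[
T=T_0,\qquad F_n=T^n1,\qquad Z_n=\int F_n\,dx\le1 .
\]
The function $\Xi(g)=\int|gx|^{-1}dx$ satisfies $\Xi(a_d)\asymp(1+|d|)e^{-|d|/2}$, and $\Xi(gh)$ and $\Xi(hg)$ are at most $\|h\|\,\Xi(g)$.

Positive constants $c,C$ may change from line to line. They may depend on $\mathcal C$ and on a number $B$ introduced below. Until stated otherwise they do not depend on $\eps$, which is assumed small.

We shall use the operator
\[
\cL f(x)=\int_{-\pi/2}^{\pi/2}\frac{f(x+t)-f(x)}{2|\sin t|}\,dt .
\]

\begin{lemma}\label{L}
For $f\in C^1(\PP)$,
\[
\cL Tf(x)=\sum_g\mu(g)|gx|^{-1}\bigl(\cL f(g\cdot x)+\sigma(g,x)f(g\cdot x)\bigr).
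\]
\end{lemma}
\begin{proof}
The integral of $f(x+t)/(2|\sin t|)$ over $\eta<|t|\le\pi/2$ equals
\[
\cL f(x)+\bigl(\log(1/\eta)+\text{const}\bigr)f(x)+o(1).
\]
We have $|\sin(g\cdot x-g\cdot y)|=|\sin(x-y)|/(|gx||gy|)$, and the derivative of $g$ at $y$ is $|gy|^{-2}$. Hence this integral for $\pi_0(g^{-1})f$ at $x$ is $|gx|^{-1}$ times the integral for $f$ at $g\cdot x$, with $\eta$ replaced by $\eta e^{-\sigma(g,x)}(1+o(1))$.
\end{proof}

\subsection{Small steps}
Put $N=\lceil\eps^{-2}\rceil$. For independent $s_1,s_2,\dots$ of law $\mu$ let $w_j=s_j\cdots s_1$.

\begin{lemma}\label{small}
\begin{enumerate}
\item[(a)] $\E\max_{j\le N}\|w_j\|^A\le C_A$ for every $A$.
\item[(b)] Given a compact set $Q\subset G$ and $\eta>0$, there is $c>0$ such that for small $\eps$ every ball of radius $\eta$ centred in $Q$ has $\mu^{*N}$-measure at least $c$.
\item[(c)] There is $B_0=B_0(\mathcal C)$ such that $Z_n\ge1/B_0$ and $\|F_n\|_{C^1}\le B_0\min F_n$ for $n\le N$. For each positive continuous $f$ there is a function $f^\sharp$ with
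\[
\|f^\sharp\|_{C^1}\le B_0\min f^\sharp,\qquad \min f^\sharp\ge B_0^{-1}\textstyle\int f ,
\]
such that the Fourier coefficient of $T^Nf-f^\sharp$ at frequency $m$ has modulus at most $B_0\eps^2(1+|m|)^4\|f\|_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry and Taylor's formula, one step multiplies the expectation of a fixed power of the Hilbert--Schmidt norm by at most $1+C_A\eps^2$. Moreover $\E s_1$ is a scalar matrix $1+O(\eps^2)$. Doob's inequality gives (a), and the assertions on $F_n$ follow.

As $\eps\to0$ along a convergent sequence of tuples, $\mu^{*N}$ tends to the law at time one of the diffusion generated by $\frac1{2q}\sum X_i^2$ (see \cite{We}). This law has full support, since the $X_i$ generate the Lie algebra \cite{SV}. This gives (b).

The $X_i$ have no common zero on $\PP$. So $\mathcal D=\frac1{2q}\sum\pi_0(X_i)^2$ is elliptic, and its heat kernel is smooth and strictly positive, uniformly on $\mathcal C$. Put $f^\sharp=e^{N\eps^2\mathcal D}f$. As operators $H^4\to L^2$ we have $T=e^{\eps^2\mathcal D}+O(\eps^4)$. Telescoping gives $T^N=e^{N\eps^2\mathcal D}+O(\eps^2)$, and the last assertion follows by duality.
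\end{proof}

\subsection{Words do not concentrate}
We need two published results.

Breuillard's strong Tits alternative \cite{Br} provides an absolute $N_0$ with the following property. If a finite symmetric set $S\ni I$ in $GL_2(\C)$ generates a group which is not virtually solvable, then $S^{N_0}$ contains two generators of a free group of rank two.

The arithmetic Nullstellensatz \cite[Theorem 1]{KPS} concerns polynomials $f_1,\dots,f_s\in\Z[x_1,\dots,x_m]$ without common complex zero, of degree at most $d$ and logarithmic height at most $H$. It gives an identity $a=\sum p_if_i$ with $a\in\Z\setminus\{0\}$ and integer polynomials $p_i$ of degree $O_m(d^m)$ and height $O_m(d^m(H+\log s+d))$.

Put $C_0=4q+3$. From now on $L$ is a large integer with $L\ge\log(1/\eps)$.

\begin{lemma}\label{nonconc}
There is $h=h(q)>0$ such that every set of matrices of diameter at most $\exp(-L^{C_0})$ has $\mu^{*L}$-measure at most $e^{-hL}$.
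\end{lemma}
\begin{proof}
Virtually solvable subgroups of $SL_2(\C)$ satisfy the law
\[
[[x^{60},y^{60}],[z^{60},t^{60}]]=I .
\]
Substitute for each variable a generator or a commutator of two generators. The $X_i$ and $[X_i,X_j]$ span $\mathfrak{sl}_2$, which is not metabelian. Hence one of these finitely many words is at distance at least $c\eps^8$ from $I$. We obtain an integer polynomial $P$ on $SL_2(\C)^q$, taken from a fixed finite list, which vanishes at all tuples generating a virtually solvable group and satisfies $|P(z_0)|\ge c\eps^8$ at $z_0=(\exp\eps X_i)_i$.

Suppose $P(z)\neq0$. By Breuillard's theorem, a fixed power of the simple random walk defined by $z$ dominates a fixed multiple of the simple random walk on a free group of rank two. By Kesten's theorem the walk has norm at most $e^{-2h}$ on $\ell^2$, with $h=h(q)>0$. So the words of length $L$ with a given value at $z$ have proportion at most $e^{-2hL}$.

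Let $\mathcal W$ be a set of words of length $L$ of larger proportion, and fix $w'\in\mathcal W$. Consider the entries of $w(z)-w'(z)$ for $w\in\mathcal W$, the polynomials $\det z_i-1$, and $1-yP(z)$. They have no common zero in $\C^{4q+1}$. Evaluating the resulting identity at $(z_0,1/P(z_0))$ gives
\[
1\le\exp(CL^{4q+2})\max_{w\in\mathcal W}\|w(z_0)-w'(z_0)\| .
\]
This proves the lemma.
\end{proof}

\subsection{Pairs of nearby words}
Let $\theta_L=\E\|w_L\|^{-1}$. We use the same letter for a word and its value.

\begin{lemma}\label{pairs}
For the integers $l\in[hL/30,\,3L^{C_0}]$ there are symmetric measures $\Pi_l$ on pairs $(b,b')$ of words of length $L$ with the following properties. The marginals of $\Pi_l$ are at most $\mu^{\otimes L}$, on its support we have $e^{-l}\le\|b^{-1}b'-I\|<e^{1-l}$, and
\[
\sum_l\sum_{b,b'}\Pi_l(b,b')\|b\|^{-1}\ge c\,\theta_L\,L/\log^2L .
\]
\end{lemma}
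\begin{proof}
All words have norm at most $e^{C\eps L}$. Consider the probability measure $Q(b)=\mu^{\otimes L}(b)\|b\|^{-1}/\theta_L$.

Divide the words into at most $e^{hL/4}$ classes, each with a centre $\bar b$ such that $\|\bar b^{-1}b-I\|\le e^{-hL/20}$ on the class. Subdivide each class according to the cube of side $2^{-j}$ containing $\bar b^{-1}b$, in a randomly shifted dyadic grid of $\R^4$. Here $2^{-j}$ runs from about $e^{-hL/20}$ to about $\exp(-2L^{C_0})$. By lemma~\ref{nonconc}, the $Q$-entropy grows by at least $hL/2$ from the first of these partitions to the last.

Let $P_j$ be the measure $Q(b)Q(b')/Q(\text{cell})$ on the pairs which lie in one cell of level $j$ but in different cells of level $j+1$. Let $p_j$ be its mass. Each cell has at most $16$ children, so the entropy gained at level $j$ is at most
\[
Cp_j\log(2/p_j)\le C(p_j\log L+L^{-C_0-1}).
\]
Hence $\sum p_j\ge cL/\log L$.

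Remove from $P_j$ the pairs with a member within $2^{-j}L^{-C_0-1}$ of a wall of level $j+1$. For a suitable shift the total mass removed is $O(1)$. The remaining pairs satisfy
\[
c\,2^{-j}L^{-C_0-1}\le\|b^{-1}b'-I\|\le C2^{-j},
\]
so each $l$ occurs for $O(\log L)$ values of $j$. Let $\Pi_l$ be the restriction of
\[
\frac{c\,\theta_L}{\log L}\min(\|b\|,\|b'\|)\sum_jP_j
\]
to the pairs belonging to $l$. It is symmetric, because $\|u^{-1}-I\|=\|u-I\|$ in $SL_2$. Since $\|b\|\asymp\|b'\|$, the required bounds follow.
\end{proof}

\subsection{Horocyclic averages}
Let $\cK$ be the space of functions $K$ on $\R$ whose Fourier transform $\hat K(\xi)=\int K(t)e^{it\xi}dt$ is of class $C^6$ and supported in $1\le|\xi|\le8$. We use the norm $\|K\|=\sum_{j\le6}\gamma^j\|\hat K^{(j)}\|_\infty$. Then $\int K=0$, and $|K(t)|+|K'(t)|\le C\|K\|(1+|t|)^{-6}$.

Put $K_a=\frac12(K+K(\cdot-a))$. By Leibniz' rule we can fix $\gamma>0$ so small that, with some $\vartheta<1$,
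\begin{equation}\label{contr}
\|K_a\|\le\vartheta\|K\|\qquad\text{for }1/10\le|a|\le1/2 .
\end{equation}

Fix a smooth $\chi$ supported in $1\le|\xi|\le8$ with $\sum_{j\in\Z}\chi(e^{-j}\xi)=1$ for $\xi\ne0$. For $f$ on $\PP$ let $\Delta_jf(x)=\int K(t)f(x+te^{-j})dt$, where $\hat K=\chi$, and let
\[
\|f\|_*=\|f\|_\infty+\sum_{j\ge-1}(2+j)\|\Delta_jf\|_\infty .
\]
Bernstein's inequality gives $\|\cL f\|_\infty\le C\|f\|_*\le C\|f\|_{C^1}$.

\begin{definition}
A function $U$ on $G$ is \emph{tame} if $U$ and its first derivatives along fixed bases of left and of right invariant vector fields are bounded by $\Xi$. We put
\[
U_n(g)=\E\,U(w_ng),\qquad U_n^K(g)=\int K(t)U_n(gn^-_t)\,dt .
\]
\end{definition}

\begin{lemma}\label{horo}
Let $\|K\|\le1$.
\begin{enumerate}
\item[(a)] If $U$ is tame, then $U_n^K$ and its derivatives along the left invariant fields are bounded by $C\|F_n\|_\infty\Xi$. Moreover $|U_0^K(k_xa_d)|\le Ce^{-d}$ for all $d\in\R$.
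\item[(b)] For $r\in\R$ and $\|v\|_{C^1}\le1$ there is a function $U$, tame after division by $C(1+|r|)^2$, such that for $d\ge0$
\[
e^{d/2+ird}\,U_n^K(k_xa_d)=\int K(t)\,T_r^nv(x+te^{-d})\,dt+O\bigl((1+|r|)e^{-d}\|F_n\|_\infty\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\E\,\Xi(w_ng)=\int|gy|^{-1}F_n(g\cdot y)dy\le\|F_n\|_\infty\Xi(g)$. With the decay of $K$ this gives the first part of (a). For the second we may assume $d\ge0$. We then use $\int K=0$ and the identity $k_xa_dn^-_t=(k_xn^-_{te^{-d}}k_x^{-1})\,k_xa_d$.

For (b), extend functions on $\PP$ to even functions on $\R^2\setminus\{0\}$, homogeneous of degree $-1-2ir$. Choose a Schwartz function $\kappa$ with $\hat\kappa=1$ on $[-8,8]$, and put $U(g)=\int\kappa(t)v(g(1,t))dt$. This is a matrix coefficient of the principal series between $v$ and a smooth vector, which gives tameness. The left side of the formula equals $\int K(t)\,T_r^nv\bigl(k_x(1,te^{-d})\bigr)dt$. Now substitute $t'=e^d\arctan(te^{-d})$ and use the bounds for $K$ and $K'$.
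\end{proof}

\subsection{The tilted walk}
In this subsection we assume, for some constant $B$,
\begin{equation}\tag{$H_n$}
\max F_m\le B\min F_m\quad\text{and}\quad|\cL F_m|\le BF_m\qquad\text{for all }m\le n .
\end{equation}
Let $m\le n$, $x\in\PP$ and $d\ge0$. The \emph{tilted walk} with horizon $m$ gives the first $j\le m$ letters the probability
\[
\mu(s_1)\cdots\mu(s_j)\,|w_jx|^{-1}\,F_{m-j}(w_j\cdot x)/F_m(x).
\]
Its \emph{position} is $x_j=w_j\cdot x$ and its \emph{depth} is $d_j=d+\sigma(w_j,x)$. Here and in subsection~\ref{decay}, $\E$ and $\Prob$ refer to this walk. For tame $U$ and $\|K\|\le1$ put
\[
V_m(x,d)=e^{d/2}\,U_m^K(k_xa_d)/F_m(x).
\]
The walk has three basic properties.

\smallskip
(T1) Given the past and the present position $x'$, the law of the next $j$ letters is within constant factors of $\mu^{\otimes j}(w)|wx'|^{-1}/Z_j$. This follows from $F_m\asymp Z_{m-j}Z_j$. In particular, parts (a) and (b) of lemma~\ref{small} hold for the tilted walk.

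\smallskip
(T2) By lemma~\ref{L}, $M_j=d_j+(\cL F_{m-j}/F_{m-j})(x_j)$ is a martingale. We have $|M_j-d_j|\le B$, and the increments of $M_j$ are at most $2B+1$.

\smallskip
(T3) The process $\mathcal N_j=e^{d_j/2}U^K_{m-j}(w_jk_xa_d)/F_{m-j}(x_j)$ is a martingale. By \eqref{iwa} and lemma~\ref{horo},
\[
\mathcal N_j=V_{m-j}(x_j,d_j)+O(\|w_j\|^5e^{-d/2}).
\]

Lemma~\ref{horo} also gives $|V_m(x,d)|\le C(1+|d|)$ and $|V_0(x,d)|\le Ce^{-d/2}$. Taking $j=m$ in (T3), we find for $d\ge0$
\begin{equation}\label{short}
|V_m(x,d)|\le Ce^{C\eps L-d/2}\qquad\text{if }m<N+L .
\end{equation}

\begin{lemma}\label{transport}
Let $D\ge0$, and let $\tau\le m$ be a stopping time with $d_j\ge D$ for all $j<\tau$. Then
\[
V_m(x,d)=\E\,V_{m-\tau}(x_\tau,d_\tau)+O(e^{-D/2}).
\]
\end{lemma}
\begin{proof}
We may assume $d\ge D$. Apply (T3) afresh at each multiple of $N$. By (T1), the total error is at most $C\,\E\sum_{iN<\tau}Y_i$, where $Y_i=\exp(-M_{iN}/2)$.

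By (T1), the martingale $M$ moves by at least $1$ in $N$ steps with probability at least $c$. Strict convexity therefore gives $\E(Y_{i+1}\mid\text{past})\ge(1+c)Y_i$. Let $i_0$ be the smaller of $\lceil\tau/N\rceil$ and $\lfloor m/N\rfloor$. Then
\[
c\,\E\sum_{i<i_0}Y_i\le\E\,Y_{i_0}\le Ce^{-D/2},
\]
the last inequality by the moment bound for at most $N$ steps after $\tau$. There is at most one further term, and it is $O(e^{-D/2})$.
\end{proof}

\section{Proof of the main result}

\subsection{Decay of horocyclic averages}\label{decay}
For tame $U$ let $\Omega(D)$ be the supremum of $|V_m(x,d)|$ over $m\le n$, $x\in\PP$, $d\ge D$ and $\|K\|\le1$. Stop the walk when its depth falls below $D$, or at the horizon. Lemma~\ref{transport} gives
\begin{equation}\label{max}
\Omega(D)\le\sup_{m,\,x,\,K,\ D-1\le d\le D}|V_m(x,d)|+Ce^{-D/2}.
\end{equation}
In particular $\Omega(0)\le C$.

\begin{proposition}\label{barrier}
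Assume $(H_n)$. Then $\Omega(D)\le C\exp(-D^c)$ for all $D\ge C(\log(1/\eps))^{C_0}$.
\end{proposition}
\begin{proof}
It suffices to show $\Omega(3L^{C_0})\le C\exp(-cL^{0.02})$. By \eqref{short} we may assume $n\ge N+L$.

\emph{Step 1: the levels.} For the walk with horizon $L$, (T2) and Azuma's inequality give $|\sigma(w_L,x)|\le L^{0.505}$ with probability at least $1/2$. For any $b$, the integral of $|bx|^{-1}$ over a set $\{x:t\le\sigma(b,x)\le t+1\}$ is at most $C/\|b\|$. Integrating over $x$ we obtain $Z_L\le CL^{0.505}\theta_L$.

Multiply the measures of lemma~\ref{pairs} by $L^{-0.51}Z_L/\theta_L\le1$, and put
\[
\lambda_l=Z_L^{-1}\sum_{b,b'}\Pi_l(b,b')\|b\|^{-1}.
\]
Replace $\Pi_l$ by zero if $\lambda_l<L^{-C_0-1}$. Then
\[
\lambda_l\le L^{-0.51},\qquad\sum_l\lambda_l\ge L^{0.48}.
\]
So the range of $l$ splits into at least $L^{0.02}$ intervals, on each of which $\sum\lambda_l\ge L^{0.45}$. Each of them contains at least $L^{0.96}$ integers.

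Let $I_1<I_2<I_3$ be three consecutive intervals, and put $D_-=\min I_1$, $D_+=\max I_3$. We claim that
\begin{equation}\label{cross}
\Omega(D_+)\le\tfrac12(1+\vartheta)\,\Omega(D_-)+Ce^{-cL}.
\end{equation}
The proposition follows by iteration.

\emph{Step 2: trials.} Put $\Lambda=L^{0.6}$. Choose a $3\Lambda$-separated set $R\subset I_2$, on which $\lambda_l>0$, with $\sum_{l\in R}\lambda_l\ge cL^{-0.15}$. Start the tilted walk at a depth $d\ge D_+$.

Whenever no trial is in progress and $|M_j-l|\le2B+1$ for some $l\in R$, the next $N+L$ steps form a \emph{trial} at $l$. Let $(x',d')$ be the state after the first $N$ of them, let $g=k_{x'}a_{d'}$, and let $b$ be the word formed by the last $L$ letters. Choose a partner $b'$ with probability $\Pi_l(b,b')/\mu^{\otimes L}(b)$, and no partner with the remaining probability. The trial is a \emph{success} if there is a partner and
\begin{itemize}
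\item the lower left entry $a$ of $g^{-1}b^{-1}b'g$ satisfies $1/10\le|a|\le1/2$;
\item the depth stays within $\Lambda$ of $l$ throughout the trial, and would also do so with $b'$ in place of $b$.
\end{itemize}
These conditions are symmetric in $b$ and $b'$.

Let $\tau$ be the first time at which a success ends, or the depth falls below $D_-+1$ (an \emph{exit}), or no trial is in progress and fewer than $N+L$ steps remain.

We show that, given the past, a trial at $l$ is a success with probability at least $c\lambda_l$. With $u=b^{-1}b'$ we have $a=e^{d'}\det(x',ux')$. The quadratic form $\det(y,uy)$ has norm comparable to $e^{-l}$, and the trial starts at depth $l+O(1)$. So for each pair $(b,b')$ the first condition holds as soon as the product of the first $N$ letters lies in a certain ball of radius $c$, centred in a fixed compact set. By (T1) and lemma~\ref{small}(b), it holds with total probability at least $c\lambda_l$.

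The second condition fails with probability at most $C\exp(-cL^{0.2})$, which is much smaller than $\lambda_l$. This follows from the moment bound for the first $N$ steps and from Azuma's inequality for the last $L$. The same bound applies to $b'$, because $\Pi_l$ is symmetric and $|b'x'|\asymp|bx'|$.

We stop at the first success. Hence the expected sum of the $\lambda_l$ over all trials begun before $\tau$ is at most $C$.

\emph{Step 3: exits are unlikely.} Consider the convex function
\[
\Phi(t)=\sum_{l\in R}\lambda_l\max(l-t,0).
\]
It vanishes at $M_0$. Outside the trials $M$ crosses no corner of $\Phi$, so there $\Phi(M_j)$ is a martingale.

During a trial at $l$, interrupted or not, the expectation of $\Phi(M_j)$ grows by at most $C\Lambda\lambda_l$. Indeed, the other terms of $\Phi$ are affine on $[l-2\Lambda,l+2\Lambda]$. By the tail bounds just used, the excursions outside this interval contribute at most $L^C\exp(-cL^{0.2})$.

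It follows that $\E\,\Phi(M_\tau)\le C\Lambda$. At an exit we have $\Phi(M_\tau)\ge cL^{-0.15}L^{0.96}$. Therefore $\Prob(\text{exit})\le CL^{-0.21}\le1/2$.

\emph{Step 4: a success causes cancellation.} Condition on the past up to the state $(x',d')$ of a trial, and let $m'$ be the number of steps then remaining. By (T3), started at $(x',d')$, the contribution of a success to $\E\,V_{m-\tau}(x_\tau,d_\tau)$ is
\begin{equation}\label{swap}
\frac{e^{d'/2}}{F_{m'}(x')}\sum_{(b,b')\text{ successful}}\Pi_l(b,b')\,U^K_{m'-L}(bg),
\end{equation}
up to $O(e^{-cL})$ times the probability of success. Here we use $\|b\|\le e^{C\eps L}$ and $d'\ge cL$.

By symmetry we may replace $U^K_{m'-L}(bg)$ in \eqref{swap} by the mean of $U^K_{m'-L}(bg)$ and $U^K_{m'-L}(b'g)$. Now $b'g=bg\,(g^{-1}ug)$, and $g^{-1}ug=n_a^-(I+O(e^{-l}))$. By lemma~\ref{horo}(a) we may therefore replace this mean by $U^{K_a}_{m'-L}(bg)$, with an error of the same size as before.

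Now use (T3) again, this time for $K_a$. By \eqref{contr}, the successes contribute at most $\vartheta\,\Omega(D_-)\Prob(\text{success})+Ce^{-cL}$ in total. The exits contribute at most $\Omega(D_-)\Prob(\text{exit})$. By \eqref{short}, the third kind of stopping contributes at most $Ce^{-cL}$. Lemma~\ref{transport} and step~3 now give \eqref{cross}.
\end{proof}

\subsection{The ground state}
The hypothesis $(H_n)$ reproduces itself.

\begin{proposition}\label{ground}
For a suitable $B$ and all small $\eps$, condition $(H_n)$ holds for every $n$.
\end{proposition}
\begin{proof}
Let $B$ be a large multiple of $B_0$. We prove $(H_n)$ with the constant $B/2$ by induction. For $n\le N$ it follows from lemma~\ref{small}(c).

Let $n>N$, and suppose that $(H_{n-1})$ holds with $B/2$. One step changes the two bounds very little, by lemma~\ref{L}. So $(H_n)$ holds with $B$, and the preceding results are available.

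Take $U$ from lemma~\ref{horo}(b) with $r=0$ and $v=1$, and put $D=\frac15\log(1/\eps)$. For $m\le n$, $0\le d\le D$ and $\|K\|\le1$, lemma~\ref{small}(c) gives
\[
\Bigl|\int K(t)F_m(x+te^{-d})\,dt\Bigr|\le C(e^{-d}+\eps^2e^{5d})Z_m ,
\]
where for $m>N$ we apply it to $f=F_{m-N}$. By \eqref{max} we get $\Omega(D)\le C\eps^{1/10}$.

Now let $f=F_{n-N}$, and estimate $\Delta_j(F_n-f^\sharp)$ in three ranges:
\begin{itemize}
\item For $j\le D$ it is at most $C\eps Z_n$, by lemma~\ref{small}(c). The same bound holds for the mean of $F_n-f^\sharp$.
\item For $D<j\le C(\log(1/\eps))^{C_0}$ it is at most $C\eps^{1/10}Z_n$, by the bound for $\Omega(D)$.
\item For larger $j$ it is at most $C\exp(-j^c)Z_n$, by proposition~\ref{barrier}.
\end{itemize}
Thus $\|F_n-f^\sharp\|_*=o(1)\min f^\sharp$ as $\eps\to0$, uniformly in $n$. Since $\|f^\sharp\|_{C^1}\le B_0\min f^\sharp$, condition $(H_n)$ holds with $B/2$.
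\end{proof}

From now on $\mu$ is fixed, and constants may depend on it. Since $Z_{m+n}\asymp Z_mZ_n$, there is $\rho_0>0$ with $F_n\asymp Z_n\asymp\rho_0^n$. By proposition~\ref{barrier} and lemma~\ref{horo}(b), $\|\Delta_jF_n\|_\infty\le C\rho_0^n\exp(-j^c)$ for $j\ge0$.

Hence a subsequence of the Ces\`aro means of $\rho_0^{-n}F_n$ converges for $\|\cdot\|_*$ to a continuous function $\phi>0$ with
\[
T\phi=\rho_0\phi,\qquad\|\Delta_j\phi\|_\infty\le C\exp(-j^c).
\]
We normalize it by $\|\phi\|_2=1$. The Schur test gives $\|T_r\|\le\|T\|=\rho_0$, and $\|T\|=\rho$ by Herz's principle \cite{He}. Lemma~\ref{L} extends to $\phi$, and $\psi=\cL\phi/\phi$ is continuous.

Let $P_M$ be the orthogonal projection onto the frequencies at most $e^M$. We have proved, for all $n$, for tame $U$ and $d\ge0$, and for $\|v\|_{C^1}\le1$:
\begin{align}
|U_n^K(k_xa_d)|&\le C\|K\|\,\rho^n\exp(-d/2-d^c),\label{A}\\
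\|(1-P_M)T_r^nv\|_2&\le C(1+|r|)^2\rho^n\exp(-M^c).\label{B}
\end{align}

\subsection{The principal series}
Put $\tau_r(g)f(x)=e^{-ir\sigma(g,x)}f(g\cdot x)$. For $F=\phi f$ and $j\ge1$, the symmetry of $\mu$ gives
\begin{equation}\label{dir}
\rho^j\|F\|_2^2-\langle T_r^jF,F\rangle=\frac12\sum_g\mu^{*j}(g)\int\frac{\phi(x)\phi(g\cdot x)}{|gx|}\,|\tau_r(g)f-f|^2\,dx .
\end{equation}

\begin{lemma}\label{weakgap}
Let $M$ be large, $|r|\le e^M$, $F=P_MF$ and $\|F\|_2=1$. Then
\[
\min(|r|,1)+\operatorname{dist}(F,\C\phi)\le M^C\bigl(\rho^2-\|T_rF\|_2^2\bigr)^{1/2}+\exp(-M^c).
\]
\end{lemma}
\begin{proof}
The support of $\mu$ generates a dense subgroup \cite{BG}. So does the support $S$ of $\mu^{*2}$, since $G$ is connected.

Every $g$ with $\|g\|\le2$ is within $e^{-10M}$ of a word $w$ in $S$ of length at most $M^C$ whose partial products are bounded. This is the Solovay--Kitaev construction \cite{DN}, which we recall in order to see the boundedness. Every $Y\in\mathfrak{sl}_2$ is a bracket of two elements of size $O(|Y|^{1/2})$. So an $\eta$-approximation $w$ improves to a $C\eta^{3/2}$-approximation $[w',w'']w$, where $w'$ and $w''$ are $\eta$-approximations of elements $O(\eta^{1/2})$-close to $I$. The length is multiplied by $5$, and the bound for the partial products by $1+O(\eta^{1/2})$. The product of the latter factors converges.

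Let $\delta$ denote the right side of the asserted inequality, with constants to be adjusted. Using \eqref{dir} with $j=2$ and telescoping along $w$, we get $\|\tau_r(w)f-f\|_2\le\delta$. The Lipschitz constant of $F$ is at most $Ce^{2M}$, and $\phi$ varies by at most $C\exp(-M^c)$ on arcs of length $e^{-M}$. Hence $\|\tau_r(g)f-f\|_2\le\delta$ for all $\|g\|\le2$.

Averaging over rotations shows that $f$ is within $\delta$ of a constant, which gives the bound for the distance. If $\delta$ is small, this constant is bounded away from zero, so $\|e^{-ir\sigma(g,\cdot)}-1\|_2\le C\delta$. Taking $g=a_t$ with $t=\min(1,1/|r|)$ gives the bound for $r$.
\end{proof}

Write $A_r=T_r/\rho$.

\begin{proposition}\label{principal}
There is $\beta>0$ such that for $\|v\|_{C^1}\le1$, with errors measured in $L^2$,
\begin{align*}
A_r^nv&=O(\exp(-n^c))&&\text{if }n^{-0.45}\le|r|\le n,\\
A_r^nv&=e^{-\beta r^2n}\langle v,\phi\rangle\phi+O(n^{-0.35})&&\text{if }|r|\le n^{-0.45}.
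\end{align*}
\end{proposition}
\begin{proof}
Let $M=n^\delta$ with $\delta>0$ small. In the first case put $G_j=A_r^jv$. By \eqref{B}, $\|(1-P_M)G_j\|_2\le\eta:=\exp(-n^c)$. Lemma~\ref{weakgap}, applied to the normalization of $P_MG_j$, gives
\[
\|G_{j+1}\|_2\le(1-n^{-0.95})\|G_j\|_2+2\eta .
\]
This proves the first assertion.

The same inequality holds for $G_j=A_0^jv-\langle v,\phi\rangle\phi$ as long as $\|G_j\|_2\ge\sqrt\eta$, because then $P_MG_j$ is almost orthogonal to $\phi$. These norms never increase, so
\begin{equation}\label{mix}
\|A_0^nv-\langle v,\phi\rangle\phi\|_2\le C\exp(-n^c).
\end{equation}

Expand $A_r=A_0+rA'+r^2A''+O(|r|^3)$. The operators $A'$ and $A''$ are bounded on $L^2$ and on $C^1$. By lemma~\ref{L}, the function $\phi_1=-i\cL\phi$ satisfies $(1-A_0)\phi_1=A'\phi$. Choose $\beta$ so that
\[
\zeta=A''\phi+A'\phi_1+\beta\phi
\]
is orthogonal to $\phi$.

For every $M$, the function $\zeta$ is within $C\exp(-M^c)$ in $L^2$ of a function of $C^1$-norm at most $e^{CM}$, since this is true of $\phi$ and $\cL\phi$. Taking for $M$ a small power of $j$ and using \eqref{mix}, we see that $\phi_2=\sum_{j\ge0}A_0^j\zeta$ converges in $L^2$. Then $\phi^{(r)}=\phi+r\phi_1+r^2\phi_2$ satisfies
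\[
A_r\phi^{(r)}=(1-\beta r^2)\phi^{(r)}+O(|r|^3).
\]
Inserting $\phi^{(r)}$ in \eqref{dir} with $j=1$ gives
\[
\beta=\frac1{2\rho}\sum_g\mu(g)\int\frac{\phi(x)\phi(g\cdot x)}{|gx|}\bigl(\sigma(g,x)+\psi(g\cdot x)-\psi(x)\bigr)^2dx .
\]
If this were zero, $\sigma$ would be bounded on the whole group generated by the support of $\mu$. This group is dense, so $\beta>0$.

Finally let $|r|\le n^{-0.45}$ and $m=\lfloor n^{0.1}\rfloor$. By \eqref{mix},
\[
A_r^mv=A_0^mv+O(m|r|)=\langle v,\phi\rangle\phi^{(r)}+O(n^{-0.35}).
\]
The remaining $n-m$ steps produce an error $O(n|r|^3)=O(n^{-0.35})$.
\end{proof}

\subsection{The discrete series}

\begin{proposition}\label{discrete}
Let $\pi$ be a discrete series representation of $G$ and $v$ an $SO(2)$-finite vector. Then $\|\pi(\mu)^nv\|\le C\rho^n\exp(-n^c)$.
\end{proposition}
\begin{proof}
We use the standard model of $\pi$ (see \cite{La}). Let $v_0$ be a vector of extreme weight $\pm2p$, where $p\ge1$, and put $U(g)=\langle\pi(g)v_0,v\rangle$. This function and its derivatives are $O(\|g\|^{-2p})$, so a multiple of $U$ is tame. We have $U_n(g)=\langle\pi(g)v_0,\pi(\mu)^nv\rangle$. Thus $|U_n|$ is right invariant under $SO(2)$, and $\|U_n\|_{L^2(G)}$ is a constant multiple of $\|\pi(\mu)^nv\|$.

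For fixed $x$, the function
\[
f(t+iy)=y^{-p}\,U_n(k_xn^-_ta_{\log(1/y)})
\]
is holomorphic or antiholomorphic on the upper half plane, and it is of Hardy class. Its Fourier transform in $t$ therefore depends on $y$ through the factor $e^{-|\xi|y}$. Decomposing by means of $\chi$, we obtain
\[
U_n(k_xa_d)=\sum_{j\in\Z}e^{p(j-d)}\,U_n^{K^j}(k_xa_j),\qquad \widehat{K^j}(\xi)=\chi(\xi)\,e^{|\xi|(1-e^{j-d})}.
\]
Here $\|K^j\|\le C\exp(-e^{j-d}/2)$. Use \eqref{A} for $j\ge0$ and lemma~\ref{horo}(a) for $j<0$. Since $p>1/2$, this gives
\[
|U_n(k_xa_d)|\le C\rho^n\exp(-d/2-d^c)\qquad(d\ge0).
\]
So outside $\mathcal B_M=\{g:\|g\|^2\le e^M\}$ the $L^2$-norm of $U_n$ is at most $C\rho^n\exp(-M^c)$.

It remains to treat functions supported in $\mathcal B_M$. Fix $x\in\PP$ and put
\[
H(g)=|gx|^{-1}\phi(g\cdot x),\qquad\ell(g)=\sigma(g,x)+\psi(g\cdot x).
\]
Consider the Markov chain which moves from $g$ to $sg$ with probability $\mu(s)H(sg)/(\rho H(g))$. By lemma~\ref{L}, $\ell$ is a martingale for this chain. By lemma~\ref{small}(b), its increment over $2N$ steps has variance at least $c$.

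The function $H'=H\cdot(4M^2-\ell^2)$ is positive at all points within $2N$ steps of $\mathcal B_M$, and on $\mathcal B_M$
\[
\sum_w\mu^{*2N}(w)H'(wg)\le\rho^{2N}(1-cM^{-2})H'(g).
\]
By the Schur test, convolution by $\mu^{*N}$ has norm at most $\rho^N(1-cM^{-2})$ on $L^2(\mathcal B_M)$. Hence for all $j$
\[
\|U_{j+N}\|_2\le\rho^N(1-cM^{-2})\|U_j\|_2+C\rho^j\exp(-M^c).
\]
Take $M=n^{1/4}$ and iterate.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the theorem]
First let $f$ be smooth, compactly supported and $SO(2)$-finite on both sides. Let $e_m$ be the Fourier basis of $L^2(\PP)$. The Plancherel formula \cite{La} gives
\[
f(g)=c_G\sum_{m,m'}\int_0^\infty f_{mm'}(r)\,\langle\pi_r(g)e_m,e_{m'}\rangle\,r\tanh(\pi r)\,dr+f_{\rm disc}(g),
\]
where $c_G>0$, the sum is finite, and
\[
f_{mm'}(r)=\int_Gf(g)\,\overline{\langle\pi_r(g)e_m,e_{m'}\rangle}\,dg
\]
is smooth and rapidly decreasing. The function $f_{\rm disc}$ is a finite sum of $SO(2)$-finite matrix coefficients of discrete series representations.

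Integrate against $\rho^{-n}\mu^{*n}$. The term $f_{\rm disc}$ contributes $O(\exp(-n^c))$, by proposition~\ref{discrete}. The range $r\ge n^{-0.45}$ contributes less than any power of $n$, by proposition~\ref{principal} and the decay of $f_{mm'}$. The remaining range contributes
\[
c_G\sum_{m,m'}f_{mm'}(0)\langle e_m,\phi\rangle\langle\phi,e_{m'}\rangle\int_0^\infty\pi r^2e^{-\beta r^2n}\,dr+O(n^{-1.7}).
\]
The sum over $m,m'$ equals $\int f(g)\langle\pi_0(g)\phi,\phi\rangle\,dg$. This proves the assertion for $f$, with
\[
\Psi(g)=\tfrac14c_G(\pi/\beta)^{3/2}\,\langle\pi_0(g)\phi,\phi\rangle ,
\]
a continuous and strictly positive function.

In particular the measures $\rho^{-n}n^{3/2}\mu^{*n}$ are uniformly bounded on compact sets. Every continuous compactly supported function is a uniform limit of functions as above with supports in a fixed compact set. The theorem follows.
\end{proof}

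\section{Optimality}

Two generators are the least possible number, since a cyclic subgroup of $G$ is never dense. The generators must also be restricted in some way. The tuples satisfying strict ping-pong conditions form a non-empty open set, and they generate discrete groups, for which no such limit theorem can hold.

The limit is not Haar measure. Since $\phi$ is bounded above and below, $\Psi$ is comparable to $\Xi$ and tends to zero at infinity.

Our $\eps_0$ depends on $\mathcal C$. For this reason the corollary gives a probability tending to one, whereas density holds with probability one in a fixed neighbourhood. We do not know whether $\eps_0$ can be chosen uniformly as the tuple approaches a proper subalgebra. Nor do we prove a spectral gap, or treat other semisimple groups.

\section{Algebraic generators}\label{earlier}

The distribution of random walks on dense subgroups of noncompact Lie groups was studied by Kazhdan \cite{Ka} for the motions of the plane. For Euclidean motion groups a general local limit theorem is due to Varj\'u \cite{V1}. For semisimple groups, Bougerol \cite{Bo} proved the local limit theorem for measures having a convolution power which is not singular to Haar measure. This excludes all finitely supported measures.

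The closest earlier result is that of Kogler \cite{Ko}. He proves a local limit theorem on the symmetric space of any noncompact simple Lie group, for measures near the identity which satisfy a Diophantine condition. His proof uses the spectral gap of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, and the finitely supported examples come from matrices with algebraic entries. The effective results of B\'enard and He also assume a Diophantine condition (see the discussion in \cite{GMSY}). It is not known whether random generators satisfy such conditions; even for $SO(3)$ this is a long-standing problem, see \cite{KR}. Kogler's theorem covers more groups, while ours covers an open set of generating tuples.

Several of our tools come from elsewhere. The final step by Fourier inversion follows \cite{Bo} and \cite{Ko}. Lemma~\ref{nonconc} is a version, uniform in $\eps$, of the weak Diophantine property which Breuillard derived from his Tits alternative \cite{Br}. The use of entropy to find pairs of nearby words, and of such pairs to smooth a measure, goes back to Varj\'u \cite{V2} and Kittle \cite{Ki}, who work under exponential separation. The operator $\cL$ comes from the standard intertwining operator at $r=0$. The new ingredients are proposition~\ref{barrier}, in which the absence of drift makes the weak Diophantine property sufficient, and the induction in proposition~\ref{ground}.

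\end{document}
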